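\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
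\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\ty}{\tilde y}
\newcommand{\tmu}{\tilde\mu}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Asymptotics of $\beta$ matrix models at criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large $N$ behaviour of the partition function of $\beta$ matrix models with a confining real-analytic potential, without assuming off-criticality. The equilibrium density may vanish to any order inside its support or at the edges, and the effective potential may vanish outside the support. For every $\beta>0$ and any number of cuts we obtain the free energy up to a bounded error. The coefficient of $\ln N$ is a sum of explicit local contributions. When $\beta$ is rational and no singular edge lies at a hard wall, we reach precision $o(1)$ and find the same Theta function as in the off-critical multi-cut regime. For every $\beta>0$, we also prove a central limit theorem for all analytic linear statistics at fixed filling fractions.
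\end{abstract}

\noindent\textbf{MSC Classification:} 60B20, 15B52, 60F05

\section{Introduction}

We study the partition function and the linear statistics of $\beta$-ensembles whose equilibrium measure has singular points. In the absence of such points the problem is settled. With one cut, the central limit theorem is due to Johansson \cite{Jo} and the $\frac1N$ expansion for all $\beta$ to Borot and Guionnet \cite{BG1}. With several cuts, Shcherbina \cite{Sh} obtained the free energy up to $o(1)$, and Borot and Guionnet \cite[Theorem 1.5]{BG} obtained it to all orders in terms of a Theta function. These results assume \emph{off-criticality}: the density is positive inside the support and behaves like a square root or an inverse square root at the edges. They also assume a \emph{control of large deviations}: the effective potential is minimal only on the support. The recent discrete theory \cite{BGG} makes assumptions of the same kind.

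For $\beta=2$, Riemann--Hilbert methods describe what happens when these assumptions fail \cite{DKMVZ,CK,CV,Cl}, and \cite{BI} gives the free energy of the critical quartic model; see also the heuristics of \cite{Ey}. For general $\beta$, the most precise result we know is that of Lebl\'e and Serfaty \cite{LS}, which gives the free energy up to $o(N)$. Bekerman, Lebl\'e and Serfaty \cite{BLS} proved a central limit theorem for test functions satisfying linear conditions at each singular point, and asked whether these conditions are necessary. Fan, Guionnet, Song and Wang \cite{FGSW} studied a zero of the effective potential outside the support, and found that it attracts particles for $\beta<1$ but not for $\beta>1$.

In this article we remove both assumptions. We compute the free energy up to $O(1)$ for every $\beta$, and up to $o(1)$ for rational $\beta$ when no singular edge lies at a hard wall. We also show that the conditions of \cite{BLS} at singular points are not necessary.

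\subsection{Definitions and assumptions}

Let $\sB\subseteq\R$ be a finite union of disjoint closed intervals of positive length, let $\beta>0$, and set
$$
Z_N=\int_{\sB^N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^N e^{-\frac{\beta N}{2}V(\lambda_i)}\,\dd\lambda_i,
\qquad \gamma=1-\frac2\beta,\qquad \fq=\frac{\beta\gamma^2}{2}=\frac\beta2+\frac2\beta-2 .
$$
We denote by $\mu$ the equilibrium measure, by $\sS$ its support, and by $U(x)=V(x)-2\int\ln|x-x'|\,\dd\mu(x')$ the effective potential. After adding a constant to $V$, we have $U\ge0$ on $\sB$ and $U=0$ on $\sS$. Let $\mathsf C=\{x\in\sB:U(x)=0\}$.

\begin{hypothesis}\label{hyp}
$V$ is continuous, and $\liminf V(x)/(2\ln|x|)>1$ as $|x|\to\infty$ in $\sB$. It is real-analytic near $\mathsf C$, and no connected component of $\sB$ is contained in $\mathsf C\setminus\sS$.
\end{hypothesis}

This is assumed throughout. It holds for every confining $V$ which is real-analytic on an interval containing $\sB$.

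\subsection{Equilibrium measure and singular points}\label{s:sing}

As recalled in \S\ref{s:loc}, $\sS$ is a union of segments $\sS_0,\dots,\sS_g$, and $\mu$ has a density $\rho$. The set $\mathcal Z$ formed by the edges and the interior zeros of $\rho$ is finite. Near $p\in\mathcal Z$ we have $\rho(x)\asymp|x-p|^{\alpha_p}$ on $\sS$, where $\alpha_p=\alpha_p^\circ+K_p$ with $K_p\in\mathbb N$ and
$$
\alpha^\circ_p=0\ \text{ at an interior point},\qquad \alpha_p^\circ=\tfrac12\ \text{ at an edge }p\notin\partial\sB,\qquad \alpha^\circ_p=-\tfrac12\ \text{ at an edge }p\in\partial\sB .
$$
Edges in $\partial\sB$ are called \emph{walls}, and $K_p$ is even unless $p$ is a wall. The \emph{singular points} are the elements of $\cP=\{p:K_p>0\}$. The set $\mathcal W=\mathsf C\setminus\sS$ of \emph{wells} is finite too, and $U(x)\asymp|x-w|^{d_w}$ in $\sB$ near $w\in\mathcal W$. The setting of \cite{BG} is $\cP=\mathcal W=\emptyset$. We define
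\begin{align}
\varkappa_p(\alpha)&=\frac{\fq\,\alpha^2}{4(\alpha+1)}-\frac{\mathbf 1_{p\text{ is an edge}}}{16(\alpha+1)},\qquad\qquad
\varkappa_{\sS}=\frac12+\sum_{p\in\mathcal Z}\varkappa_p(\alpha_p),\nonumber\\
\varkappa&=\varkappa_\sS+\sum_{w\in\mathcal W}\ \max_{n\in\{0,1,2,\dots\}}\Big[\Big(1-\frac\beta2\Big)\Big(1-\frac1{d_w}\Big)n-\frac{\beta n^2}{2d_w}\Big].\label{kappa}
\end{align}

Write $\Sigma(\mu_1,\mu_2)=\iint\ln|x-x'|\,\dd\mu_1(x)\dd\mu_2(x')$ and $\mathrm{Ent}[\mu]=-\int\rho\ln\rho$. With our normalisation of $V$, the first two coefficients of the free energy in \cite{BG} read
$$
F^{\{-2\}}[\mu]=-\tfrac\beta2\Sigma(\mu,\mu),\qquad
F^{\{-1\}}[\mu]=\big(1-\tfrac\beta2\big)\big(\mathrm{Ent}[\mu]-\ln\tfrac\beta2\big)+\tfrac\beta2\ln\tfrac{2\pi}{e}-\ln\Gamma\big(\tfrac\beta2\big).
$$
Let $\sigma(z)\sim z^{g+1}$ be the square root of $\prod_{p\text{ edge}}(z-p)$ which is holomorphic off $\sS$. For $\bm m\in\R^g$, let $\omega_{\bm m}$ be the signed measure on $\sS$ which has mass $m_h$ on $\sS_h$ for $1\le h\le g$, and whose Stieltjes transform $\varpi_{\bm m}$ is a polynomial of degree less than $g$ divided by $\sigma$. We define a symmetric matrix $\bm\tau$ and a vector $\bm v$ by
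$$
\ii\pi\,\bm m\cdot\bm\tau\cdot\bm m=\tfrac\beta2\Sigma(\omega_{\bm m},\omega_{\bm m}),\qquad
2\ii\pi\,\bm v\cdot\bm m=\big(\tfrac\beta2-1\big)\int\ln\rho\;\dd\omega_{\bm m}.
$$
Finally, $\bm\epsilon_\star=(\mu(\sS_h))_{1\le h\le g}$, and the Theta function is
$$
\vartheta\big[\begin{smallmatrix}\bm a\\ \bm 0\end{smallmatrix}\big](\bm v|\bm\tau)=\sum_{\bm m\in\mathbb Z^g+\bm a}e^{\ii\pi\bm m\cdot\bm\tau\cdot\bm m+2\ii\pi\bm v\cdot\bm m}\qquad(\text{equal to $1$ if }g=0).
$$

\subsection{Main result with fixed filling fractions}

Let $\sA=\bigcup_h\sA_h$, where the segment $\sA_h$ is a small enough neighbourhood of $\sS_h$ in $\sB$, and let $r_0>0$ be small enough. Let $f$ be real on $\sA$ and holomorphic at distance at most $2r_0$ from $\sA$, with sup norm $\|f\|$ there. Given $N_0+\dots+N_g=N$, we set
$$
m_h=N_h-N\epsilon_{\star,h},\qquad \fm=1+|\bm m|+\|f\|,
$$
and we define $\Phi=\Phi_N(\bm m,f)$ by
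\begin{multline}\label{Phi}
\frac{N!}{\prod_hN_h!}\int_{\prod_h\sA_h^{N_h}}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i e^{-\frac\beta2(NV+f)(\lambda_i)}\dd\lambda_i\\
=N^{\frac\beta2N}\exp\Big(N^2F^{\{-2\}}[\mu]+NF^{\{-1\}}[\mu]-\frac{\beta N}2\int f\dd\mu+\Phi\Big).
\end{multline}
The constant term requires one more assumption.

\begin{hypothesis}\label{rat}
Either $\cP=\emptyset$, or $\beta$ is rational and $\cP$ contains no wall.
\end{hypothesis}

\begin{theorem}\label{fixed}
\begin{itemize}
\item[(i)] There exist $\varepsilon,c,C>0$ such that, for $N$ large and $\fm\le\varepsilon N$,
$$-C\fm^2\le\Phi_N(\bm m,f)-\varkappa_\sS\ln N\le C(1+\|f\|^2)-c|\bm m|^2 .$$
\item[(ii)] Let $\mathsf M$ and $\mathsf Q$ be the linear and quadratic forms \eqref{MQ}. Uniformly for bounded $\fm$,
$$\Phi_N(\bm m,f)-\Phi_N(\bm m,0)=-\tfrac\beta2\Big(\int f\dd\omega_{\bm m}+\mathsf M[f]\Big)+\tfrac{\beta^2}8\mathsf Q[f]+o(1).$$
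\item[(iii)] Under Hypothesis \ref{rat}, there is a constant $F^{\{0\}}$ such that, uniformly for bounded $\bm m$,
$$\Phi_N(\bm m,0)=\varkappa_\sS\ln N+F^{\{0\}}+\ii\pi\bm m\cdot\bm\tau\cdot\bm m+2\ii\pi\bm v\cdot\bm m+o(1).$$
\end{itemize}
\end{theorem}

\subsection{Main results for the initial model: partition function}

\begin{theorem}\label{main1}
For every $\beta>0$,
$$
\ln Z_N=N^2F^{\{-2\}}[\mu]+\tfrac\beta2N\ln N+NF^{\{-1\}}[\mu]+\varkappa\ln N+O(1).
$$
\end{theorem}

\begin{theorem}\label{main2}
Under Hypothesis \ref{rat},
$$
Z_N=N^{\frac\beta2N+\varkappa}\,e^{N^2F^{\{-2\}}[\mu]+NF^{\{-1\}}[\mu]}\Big\{\sum_{\bm n}C_{\bm n}\,\vartheta\big[\begin{smallmatrix}-(N-|\bm n|)\bm\epsilon_\star\\ \bm 0\end{smallmatrix}\big](\bm v_{\bm n}|\bm\tau)+o(1)\Big\}.
$$
The sum runs over the finitely many $\bm n=(n_w)_{w\in\mathcal W}$ achieving the maxima in \eqref{kappa}, and $|\bm n|=\sum_wn_w$. The constants $C_{\bm n}>0$ and $\bm v_{\bm n}\in(\ii\R)^g$ do not depend on $N$. If there is no well, there is a single term, with $C_{\bm 0}=e^{F^{\{0\}}}$ and $\bm v_{\bm 0}=\bm v$.
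\end{theorem}

In particular, Theorem \ref{main2} covers every confining real-analytic potential on $\R$ for $\beta=1,2,4$. A regular soft edge contributes $\frac{\fq-1}{24}$ to $\varkappa$ and a regular hard edge contributes $\frac{\fq-1}8$, as in \cite{BG}. For $V(x)=\frac{x^4}4-x^2$, where $\rho=\frac{x^2}{2\pi}\sqrt{4-x^2}$, we find $\varkappa=\frac5{12}(\fq+1)$. At $\beta=1$ this is $\frac58$, whereas a regular one-cut potential gives $\frac{11}{24}$. A quadratic well contributes exactly when $\beta<1$, in agreement with \cite{FGSW}.

These theorems stop short of an expansion to all orders, which we do not obtain in the critical case, and $F^{\{0\}}$ is not computed. Rationality of $\beta$ enters only through a uniqueness theorem of Bourgade and Huang \cite{BH}, which they conjecture for all $\beta>0$.

\subsection{Central limit theorem}

Taking $f$ proportional to a test function in Theorem \ref{fixed}(ii) gives Gaussian fluctuations at fixed filling fractions. If there is no well, all particles lie in $\sA$ with probability tending to $1$ \cite[Lemma 3.1]{BG}. Hence:

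\begin{corollary}
Let $\beta>0$, $g=0$ and $\mathcal W=\emptyset$. For every $\varphi$ real-analytic near $\sS$, the variable $\sum_i\varphi(\lambda_i)-N\int\varphi\,\dd\mu$ converges in law to a Gaussian of mean $\mathsf M[\varphi]$ and variance $\mathsf Q[\varphi]$.
\end{corollary}

\subsection{Strategy of the proof}

As in \cite{BG1,BG}, we interpolate between equilibrium measures with the same support, and we compute the derivative of the free energy from the Dyson--Schwinger equations. Our path fills in the zeros of $\rho$ one scale after another and ends at an off-critical potential (Section \ref{s:def}). Each scale contributes equally, which produces the new multiple of $\ln N$ (Sections \ref{s:cor} and \ref{s:pf}). The vector fields involved are those of the transport method \cite{BFG,BLS}.

The main difficulty is an a priori bound down to the scale of one particle, because the inverse of the master operator is unbounded at a singular point. We prove it in Section \ref{s:DS}. A moment estimate in the spirit of \cite{BMP} turns the Dyson--Schwinger equations into approximate algebraic equations. We then argue by blow-up, as in \cite{Si}, and exclude the nonlinear limits by a maximum principle related to the sliding method \cite{BN}.

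Section \ref{s:ref} contains two more ingredients. An interior zero carries a mode which does not decay across scales, and an argument of Mermin--Wagner type \cite{MW} removes it. Moreover, the single microscopic step of the path is made in a regular environment, where \cite{BH} identifies the limit. Section \ref{s:sum} sums over filling fractions and wells.

The sign $\oint$ includes the factor $\frac{\dd z}{2\ii\pi}$. Unless stated otherwise, constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $N,\bm m,f$ and of the deformation, and $N$ is large.

\section{Deformations of the equilibrium measure}\label{s:def}

\subsection{Local structure}\label{s:loc}

Let $W(z)=\int\frac{\dd\mu(x)}{z-x}$, $y=\frac{V'}2-W$ and $L_0(z)=\prod_{p\text{ wall}}(z-p)$. The leading order Dyson--Schwinger equation says that $L_0y^2$ is holomorphic near $\sS$; see \cite{DKM} and \cite[Appendix A]{BG}. We have $y(x\pm\ii0)=\pm\ii\pi\rho(x)$ on $\sS$, and $y=U'/2$ off $\sS$. Together with $\rho\ge0$ and $U\ge0$, this gives the structure of $\sS$ and the exponents of \S\ref{s:sing}. It also shows that, in $\sA_h$, $y$ is negative to the left of $\sS_h$ and positive to its right. Thus $\mathsf C\setminus\sS$ is compact, and it is finite by Hypothesis \ref{hyp}.

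We choose $\sA$ and $r_0$ so that $L_0y/\sigma$ is holomorphic at distance at most $2r_0$ from $\sA$, and vanishes there only at the points $p\in\cP$, with order $K_p$. We also require distinct points of $\mathcal Z\cup\mathcal W\cup\partial\sA$ to be at distance at least $10r_0$. We set
$$
\sU=\{z:\dist(z,\sA)\le r_0\},\qquad \bar\alpha=\max(1,\max_p\alpha_p),\qquad \delta=\frac1{10(\bar\alpha+1)}.
$$
The points of $\mathcal Z$ cut $\sS$ into segments, called \emph{pieces}. The index $p$ is dropped when it is clear.

\subsection{Admissible deformations}

For $p\in\cP$ let $x_p=\pm(z-p)$, with the sign chosen so that small $x_p>0$ lie in $\sS$. Fix an integer $k\ge\bar\alpha+5$ and consider the profile
$$
H_p(x)=1+\frac{b_px^{K_p}-1}{(1+x^{K_p})^k},\qquad 0\le b_p\le b_p^*,
$$
where $b_p^*>0$ is the unique value of $b_p$ for which $\int_0^\infty x^{\alpha_p^\circ}(H_p(x)-1)\dd x=0$. The function $H(x)/x^K$ is positive and decreasing on $[0,\infty)$, and $H(x)=1+O(|x|^{-\bar\alpha-4})$ at infinity. The poles and the non-zero zeros of $H$ stay in a compact set disjoint from $[0,\infty)$. If $p$ is not a wall, $H$ is even.

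For $0\le\eta_p\le R_p$ with $R_p>0$ small enough, and with the convention $H(x/0)=1$, we define
\begin{equation}\label{defy}
\ty=y\,(1+\fp)\prod_{p\in\cP}\frac{H_p(x_p/\eta_p)}{H_p(x_p/R_p)},\qquad \tmu=\frac{\ty}{y}\,\mu .
\end{equation}
Here $\fp$ is a real polynomial, chosen so that $\tmu$ and $\mu$ give the same mass to each piece. We take it in a fixed space on which $\fp\mapsto(\int_I\fp\,\dd\mu)_{I\text{ piece}}$ is bijective. It then exists, is unique, and tends to $0$ with the $R_p$. If $\eta_p=R_p$ for all $p$, then $\ty=y$. The exponent of the density $\tilde\rho$ at $p$ is $\alpha_p$ if $\eta_p>0$, and $\alpha_p^\circ$ if $\eta_p=0$.

Let $\tilde W$ be the Stieltjes transform of $\tmu$. The function $\ty+\tilde W$ has no jump on $\sS$ and at most inverse square root singularities there, so it is holomorphic near $\sA$. Let $\tilde V$ be the primitive of $2(\ty+\tilde W)$ which equals $2\int\ln|\cdot-x|\,\dd\tmu(x)$ on $\sS$. Its effective potential vanishes on $\sS$ and has derivative $2\ty$ on $\sA\setminus\sS$, so it is positive there. Therefore $\tmu$ is the equilibrium measure of $\tilde V$ on $\sA$. If all $\eta_p$ vanish, $\tilde V$ satisfies the hypotheses of \cite{BG}.

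The number of particles within distance $r$ of $p$ is of order
$$
M_p(r)=Nr^{\alpha_p+1}\,\frac{\min(1,r/\eta_p)^{K_p}}{\min(1,r/R_p)^{K_p}} .
$$
We have $M_p(r)\ge Nr^{\alpha_p+1}$ and
\begin{equation}\label{growth}
(r'/r)^{\alpha_p^\circ+1}\le M_p(r')/M_p(r)\le(r'/r)^{\alpha_p+1}\qquad(r\le r').
\end{equation}
The microscopic scale $\ell_p$ is defined by $M_p(\ell_p)=1$. The inner scale $e_p$ is $\eta_p$ if $\eta_p>0$, and $R_p$ otherwise. The deformation is \emph{admissible} if $e_p\ge\ell_p$ for all $p$, which is always assumed below. We set
$$
r(z)=\min\big(r_0,\min_p\max(|z-p|,\ell_p)\big),\qquad M(z)=\begin{cases}M_p(r(z))&\text{if }|z-p|<r_0,\ p\in\cP,\\ N&\text{otherwise.}\end{cases}
$$
Let $\tilde r$ be defined like $r$, with $e_p$ in place of $\ell_p$. We fix a small $c_0>0$ such that the zeros and poles $\zeta\ne p$ of the profiles in \eqref{defy} satisfy $\dist(\zeta,\sA)\ge10c_0\tilde r(\zeta)$. The strips
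$$\sT_j=\{z:\dist(z,\sA)\le jc_0\tilde r(z)\},\qquad 1\le j\le6,$$
avoid these points. Contour integrals are over $\partial\sT_4$ unless stated otherwise. On $\sT_6\setminus\sT_1$, and for fixed $a>0$,
\begin{equation}\label{sizes}
N|\ty|\asymp\frac Mr,\qquad r^{\frac12}\lesssim\Big(\frac MN\Big)^{5\delta},\qquad
\int_{\partial\sT_j}\frac{|\dd z|}{rM^{a}}\lesssim \big(\min_pM_p(e_p)\big)^{-a},\qquad \int_{\partial\sT_j}\frac{M^a|\dd z|}{r}\lesssim N^a,
\end{equation}
where the minimum is $N$ if $\cP=\emptyset$. The same bounds hold for the \emph{narrow} strips, defined with $\ell_p$ in place of $e_p$.

Let $\Delta$ denote the difference between two deformations, or the derivative along a family. We set $\Delta U(z)=2\int^z\Delta\ty$, starting from an edge of the nearest cut. Since the masses of the pieces are fixed, $\Delta U$ is single-valued in a neighbourhood of $\sA$ minus $\sS$. It has opposite boundary values on $\sS$ and vanishes on $\mathcal Z$. Moreover,
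\begin{equation}\label{VU}
\Delta\tilde V-\Delta U=2\int\ln(z-x)\,\dd\Delta\tmu(x)\quad\text{is holomorphic off $\sS$ and is $O(1/z)$.}
\end{equation}

\subsection{The interpolation path}\label{s:path}

\begin{lemma}\label{chooseb}
For $0<\eta\le R$, there is $b\in[0,b^*]$, depending only on $\eta/R$, such that
$$\int_0^\infty x^{\alpha}\,\frac{H(x/\eta)-1}{H(x/R)}\,\dd x=0 .$$
It tends to $b^*$ as $\eta/R\to0$.
\end{lemma}
\begin{proof}
The integral is negative for $b=0$. It is nonnegative for $b=b^*$, because $H-1$ changes sign once, from negative to positive, and $x^K/H(x/R)$ increases. As $\eta/R\to0$, the equation divided by $R^K\eta^{\alpha^\circ+1}$ converges to a positive multiple of the one defining $b^*$.
\end{proof}

Let $1\le T_0\le T$ and let $s>0$ be small. Put $R_p=(T/N)^{1/(\alpha_p+1)}$ and $\eta_p(t)=R_p(t/T)^{1/(\alpha_p^\circ+1)}$. Choose $b_p$ by Lemma \ref{chooseb} with $\eta=\eta_p(T_0)$. Our path starts at $y$ and has three parts.
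\begin{itemize}
\item[(A)] Take $\eta_p=\eta_p(t)$, with $t$ decreasing from $T$ to $T_0$.
\item[(B)] Replace $\eta_p(T_0)$ by $0$, for one $p$ after another.
\item[(C)] Take $R_p=(t/N)^{1/(\alpha_p+1)}$, with $t$ increasing from $T$ to $sN$.
\end{itemize}
Along (A) and (C) we have $M_p(e_p)=t$, and a dot denotes $\partial_t$. The final potential $V^s$ is off-critical and independent of $N$.

\begin{lemma}\label{psi}
Along (A) and (C), $\dot\fp=O(1/N)$. The function $\psi=\dot U/(2\ty)$ is holomorphic in $\sT_6$ and vanishes on $\mathcal Z$. It satisfies $|\psi|\lesssim r/M$ on $\sT_6\setminus\sT_1$.
\end{lemma}
\begin{proof}
In $\sT_6$ we have $|\partial_t\ln H(x/e)|\lesssim t^{-1}\min(1,e/|x|)^{\bar\alpha+4}$. By \eqref{growth}, the integral of this bound against $N|\ty||\dd z|$ is $O(1)$. Differentiating the mass constraints gives $\dot\fp=O(1/N)$, and then $N\dot U=O(1)$. Both $\dot U$ and $\ty$ change sign across $\sS$. At each point of $\mathcal Z$, the order of $\dot U$ exceeds that of $\ty$ by at least one. We conclude by \eqref{sizes}.
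\end{proof}

For a step of (B) at $p$, the superscripts $0$ and $1$ refer to the deformations before and after the step. We write $\eta=\eta_p(T_0)$ and $\Theta=N(U^0-U^1)$, and we use the strips of $y^0$.

\begin{lemma}\label{stepBdet}
Fix $T_0$. Uniformly in $T$, we have $|\Theta(z)|\lesssim\eta/|z-p|$ on $\partial\sT_4$, and the quantities
$$
\mathcal E_1=N^2\,\Sigma(\mu^0-\mu^1,\mu^0-\mu^1),\qquad \mathcal E_2=N\big(\mathrm{Ent}[\mu^0]-\mathrm{Ent}[\mu^1]\big)
$$
are bounded. If $T\to\infty$ and $T/N\to0$, then $\mathcal E_1$ and $\mathcal E_2$ converge, $\Theta(p+\eta\zeta)$ converges locally uniformly on the rescaled contour, and $N\eta y^1(p+\eta\zeta)$ converges to a non-zero multiple of a branch of $\zeta^{\alpha_p^\circ}$.
\end{lemma}
\begin{proof}
Near $p$, $y^1$ is a constant times $x^\alpha(1+O(x))/H(x/R)$. Consider the integral of $Ny^1(H(x/\eta)-1)$ from $p$. Its leading part tends to $0$ as $x\to+\infty$ by Lemma \ref{chooseb}, and also as $x\to-\infty$ when $p$ is not a wall, since $H$ is even. By \eqref{growth}, this part is $O(\eta/|x|)$. The correction $O(x)$ and the region $|x|\ge r_0$ contribute $O(\eta)$. Hence $N(\fp^0-\fp^1)=O(\eta)$, and the bound on $\Theta$ follows. We also get
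$$N(\rho^0-\rho^1)=N\rho^1\,(H(x/\eta)-1)+O(\eta)\rho^1,$$
so $N(\mu^0-\mu^1)$ has bounded variation. By \eqref{VU} and conservation of mass,
$$
2\mathcal E_1=\oint N(W^0-W^1)\Theta,\qquad
\mathcal E_2=-N\int\rho^0\ln\frac{\rho^0}{\rho^1}-N\int(\rho^0-\rho^1)\ln\frac{\rho^1}{\rho^1|_{x=\eta}} .
$$
In the variable $x/\eta$, up to a total error $O(\eta\ln N)$, the integrands are dominated by fixed integrable functions. They converge in the stated regime, because $\eta/R\to0$, $R\to0$ and $b\to b^*$. The same rescaling gives the last two claims.
\end{proof}

\section{Dyson--Schwinger equations and the a priori bound}\label{s:DS}

In Sections \ref{s:DS}--\ref{s:ref}, $\E$ refers to the model \eqref{Phi} with $NV+f$ replaced by $Q=N\tilde V+f$. With $\nu=\sum_i\delta_{\lambda_i}$, we set
$$
Y(z)=\frac{Q'(z)}2-\int\frac{\dd\nu(x)}{z-x},\qquad X(z)=N\ty(z)-Y(z)=\int\frac{\dd(\nu-N\tmu)(x)}{z-x}-\frac{f'(z)}2 .
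$$
Let $\mathcal R=\{z\in\sU:\dist(z,\sA)\ge c_0r(z)\}$ and $\fK=1+\fm N^{-\delta}$. This section proves the following bound.

\begin{proposition}\label{local}
There is $\varepsilon>0$ such that, for $\fm\le\varepsilon N$ and each $q<\infty$,
$$\Big\|\sup_{z\in\mathcal R}\frac{r(z)|X(z)|}{M(z)^{\delta}}\Big\|_{L^q}\le C_q\,\fK .$$
\end{proposition}

\subsection{The equations}

Suppose $N\to\infty$ and $\fm/N\to0$. Since $|\ty|\lesssim1/|\sigma|$ on $\sA$, $Q/N$ converges uniformly on $\sA$ along a subsequence. The limit has equilibrium filling fractions $\bm\epsilon_\star$, and its effective potential is positive off $\sS$. By \cite[Proposition 3.4]{BG}, the probability of finding a particle in a given closed set disjoint from $\sS$ is then exponentially small. Arguing by contradiction, we find $\varepsilon>0$ with the following property: for $N\ge1/\varepsilon$ and $\fm\le\varepsilon N$, a particle lies within $r_0$ of $\partial\sA\setminus\sS$ with probability at most $e^{-\varepsilon N}$.

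For a $\mathcal C^1$ vector field $\phi$ vanishing at the walls, let $\partial_\phi=\sum_i\phi(\lambda_i)\partial_{\lambda_i}$ and
$$
\cD[\phi]=\iint\frac{\phi(x)-\phi(x')}{x-x'}\dd\nu(x)\dd\nu(x')-\gamma\int\phi'\dd\nu-\int Q'\phi\,\dd\nu .
$$
We cut off $\phi$ near $\partial\sA\setminus\sS$ and integrate by parts. This gives
\begin{equation}\label{IBP}
\E\big[F\,\cD[\phi]\big]=-\tfrac2\beta\,\E[\partial_\phi F]+O(e^{-\varepsilon N/2}),
\end{equation}
provided that the $\mathcal C^1$ norms of $\phi$ and $F$ are bounded by powers of $N$, as they will be.

Let $D$ be the square of the monic real polynomial whose roots are the poles of the $H_p(x_p/\eta_p)$ and the zeros other than $p$ of the $H_p(x_p/R_p)$. Let $L=L_0D^2$. Then $DQ'$ and $L\ty^2$ are holomorphic near $\sU$, and $DQ'=O(N)$ by the maximum principle. For $\phi_z(x)=L(x)/(z-x)$, completing the square gives
\begin{equation}\label{DS}
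\cD[\phi_z]=L\,(X^2-2N\ty X-\gamma Y')(z)-\cB(z),
\end{equation}
with $\cB$ holomorphic near $\sU$. More precisely, $\cB$ is the sum of a deterministic function, a random polynomial of degree less than $\deg L$, and $-\int\frac{(LQ')(z)-(LQ')(x)}{z-x}\dd\nu(x)$.

\subsection{The equations at a given scale}\label{s:scale}

Fix $p\in\cP$ and a small $r\ge\ell_p$, and write $z=p+r\zeta$, $\lambda_i=p+r\xi_i$ and $M=M_p(r)$. We denote by $\hat X,\hat Y,\hat y$ the functions $rX,rY,rN\ty$ of $\zeta$, and by $\hat\sA$ the rescaled domain. Let $\hat D,\hat L_0$ be $D,L_0$ as polynomials in $\zeta$, each divided by the largest modulus of its coefficients. Set $\hat L=\hat L_0\hat D^2$, and rescale $\cB$ so that \eqref{DS} keeps its form.

Fix an integer $J\ge\deg L+\bar\alpha+2$, and let $\Pi_J(\zeta)=\prod_{j=1}^J(\zeta^2+j^2)$. The operator $\cI_J$ subtracts from a function its interpolation polynomial at the roots of $\Pi_J$. If $u$ is holomorphic in $\sU$, then $\cI_J[u(p+r\zeta)]=O(r^{2J}\sup|u|)$ on bounded sets. The normalising constants above are $\gtrsim r^{\deg L}$, and $Nr^{2J-\deg L}\le rM$. So the function $\Psi=\hat D\hat Y$ satisfies
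\begin{equation}\label{rep}
\cI_J\Psi(\zeta)=-\Pi_J(\zeta)\int\frac{\dd\hat\nu(\xi)}{\zeta-\xi}+O(rM),\qquad \hat\nu=\sum_i\frac{\hat D(\xi_i)}{\Pi_J(\xi_i)}\,\delta_{\xi_i}\ \ge0 .
\end{equation}
In the same way, the divided difference of $\Psi$ at the roots of $\Pi_J$ equals $\hat\nu(\R)+O(rM)$. Setting $G=(M^2+\sum_{j=1}^J|\Psi(\ii j)|^2)^{1/2}$, we obtain
\begin{equation}\label{mass}
\hat\nu(\R)\lesssim G,\qquad |\Psi|\lesssim G\ \text{ on bounded sets at positive distance from }\hat\sA .
\end{equation}
Let $\mathsf K=\{|\zeta|\le3J,\ \dist(\zeta,\hat\sA)\ge c_0/4\}$, and define
$$
\hat\cD=\cI_{2J}\big[\hat L(\hat X^2-2\hat y\hat X-\gamma\hat Y')-\hat\cB\big],\qquad \cN_{p,r}=\sup_{\mathsf K}\frac{|\hat\cD|}G,\qquad
\cN_0=\sup\frac{\dist(z,\sA)^4\,|\cD[\phi_z]|}{N},
$$
where the last supremum is over $z\in\sU$ with $\dist(z,\sA)\ge N^{-3}$.

\begin{lemma}\label{noise}
All moments of $\cN_{p,r}$ and $\cN_0$ are bounded.
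\end{lemma}
\begin{proof}
By linearity, $\hat\cD(\zeta)=\cD[\phi]$, where in the rescaled variable
$$\phi(\xi)=\frac{\Pi_{2J}(\zeta)\hat L(\xi)}{\Pi_{2J}(\xi)(\zeta-\xi)} .$$
For $\zeta$ near $\mathsf K$ we have $|\phi|\lesssim\hat D/\Pi_J$ on $\hat\sA$, so $\sum_i|\phi(\xi_i)|\lesssim G$. Let $\phi_1$ be the real or the imaginary part of $\phi$. Then $|\partial_{\phi_1}\Psi|\lesssim G$ near $\mathsf K$, and $|\partial_{\phi_1}G|\lesssim G$.

Up to a deterministic term, $\hat L(\hat X^2-2\hat y\hat X-\gamma\hat Y')$ equals $\hat L_0(\Psi^2-\gamma\hat D\Psi'+\gamma\hat D'\Psi)$. The description of $\cB$ gives $|\partial_{\phi_1}\cI_{2J}\hat\cB|\lesssim MG$. Hence $|\partial_{\phi_1}\cD[\phi_1]|\lesssim G^2$.

Let $A=\cD[\phi_1]/G$. Equation \eqref{IBP} with $F=A^{2q-1}/G$ yields
$$\E A^{2q}\le C_q\big(\E A^{2q-2}+\E|A|^{2q-1}+1\big),$$
which bounds $\E A^{2q}$. The mean value inequality for holomorphic functions gives the supremum over $\mathsf K$. The argument for $\cN_0$ is the same, with the deterministic normalisation $N\dist(z,\sA)^{-2}$ in place of $G$.
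\end{proof}

By the definition of $\hat\cD$, there is a real polynomial $P$ of degree less than $4J$ such that, on $\mathsf K$,
\begin{equation}\label{alg}
\hat L(\hat X^2-2\hat y\hat X)=P+O\Big((\cN_{p,r}+1)G+rMN^{-1}\sup_\sU|\cB|\Big).
\end{equation}

\subsection{Proof of Proposition \ref{local}}

\textbf{Step 1: reduction to a deterministic inequality.} Let
$$\cN=1+N^{-\delta}\cN_0+\sum_{p,r}M_p(r)^{-\delta}\cN_{p,r},$$
where $r$ runs over the scales $2^j\ell_p$ below a small constant. By Lemma \ref{noise} and \eqref{growth}, all moments of $\cN$ are bounded.

For $\Lambda\ge1$, let $r_{p,\Lambda}\le r_0$ solve $M_p(r)^{1-\delta}=\Lambda$, and set $r_{p,\Lambda}=r_0$ if there is no solution. We use the weight $\Omega_\Lambda=\Lambda M^\delta\theta$. Here $\theta(z)=\min(1,r(z)/r_{p,\Lambda})^{1/2}$ within distance $r_0$ of a singular point $p$ which is not a wall, and $\theta=1$ elsewhere. At such a point $M_p$ grows at least linearly, so
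\begin{equation}\label{theta}
\Lambda\theta\ge\Lambda^{1-\frac1{2(1-\delta)}}\ge\Lambda^{1/3}.
\end{equation}
Let $\Lambda$ be the smallest number $\ge1$ such that $r|X|\le\Omega_\Lambda$ on $\mathcal R$. It suffices to prove, for every configuration, that
$$\Lambda\le C(\cN^3+\fK).$$
Note that \eqref{DS} on $\partial\sU$ and the maximum principle give
\begin{equation}\label{Bbound}
\sup_\sU|\cB|\lesssim N^{1+\delta}(\Lambda+\cN).
\end{equation}

Suppose that $\Lambda/(\cN^3+\fK)\to\infty$ along a sequence of models and configurations. Then $N\to\infty$. Choose $z_*\in\mathcal R$ with $r(z_*)|X(z_*)|\ge\frac12\Omega_\Lambda(z_*)$. We pass to subsequences freely.

\medskip\noindent\textbf{Step 2: the case $r(z_*)\to0$.} Let $p$ be the nearest singular point. Choose $r=2^j\ell_p$ with $r/2<r(z_*)\le r$, and let $\Xi$ be the value of $\Omega_\Lambda$ at distance $r$ from $p$. Then $G\lesssim M+\Xi$. By \eqref{theta}, $\cN_{p,r}+1=o(\Xi)$, and in particular $\Xi\to\infty$. Moreover $\Lambda N^\delta\lesssim\Xi r^{-3/5}$. So \eqref{alg} becomes
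\begin{equation}\label{alg2}
\hat L(\hat X^2-2\hat y\hat X)=P+o\big(\Xi(M+\Xi)\big)\quad\text{on }\mathsf K .
\end{equation}
The domain $\hat\sA$ tends to $\R$, or to a half-line if $p$ is a wall. We denote the limit by $\sA_\infty$, and by $\mathcal C$ the cone $\{\dist(\zeta,\sA_\infty)\ge c_0|\zeta|\}$. We may assume that $\hat L\to L_\infty\ne0$ and $P/(\Xi(M+\Xi))\to P_\infty$. We may also assume that $\hat y/M$ tends to a non-zero multiple of $\zeta^{\alpha^\circ}$ times a real rational function. The non-zero zeros and poles of this limit and of $L_\infty$ are interior to $\mathcal C$.

If $p$ is not a wall, \eqref{growth} shows that $\Xi/M$ tends to $0$, stays of order $1$, or tends to $\infty$, according as $r/r_{p,\Lambda}$ tends to $\infty$, stays of order $1$, or tends to $0$. If $\Xi\lesssim M$, then $r/\ell_p\to\infty$. In that case the definition of $\Lambda$ shows that any limit $X_\infty$ of $\hat X/\Xi$ satisfies, in $\mathcal C$,
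\begin{equation}\label{twosided}
|X_\infty|\lesssim|\zeta|^{-9/10}\quad(|\zeta|\ge1),\qquad |X_\infty|\lesssim|\zeta|^{\delta/2-1}\quad(|\zeta|\le1).
\end{equation}

\emph{(a) $\Xi/M\to0$.} With $y_\infty=\lim\hat y/M$, we get $X_\infty=-P_\infty/(2L_\infty y_\infty)$ in the interior of $\mathcal C$, where $X_\infty$ is holomorphic. So $X_\infty$ is a finite sum of integer or half-integer powers of $\zeta$. No such power satisfies \eqref{twosided}, hence $P_\infty=0$. Now \eqref{alg2} shows that $\hat X/\Xi\to0$ uniformly on $\mathcal C\cap\{\frac12\le|\zeta|\le1\}$; near the zeros of $L_\infty y_\infty$ we use the maximum principle. This contradicts the choice of $z_*$.

In the two remaining cases, \eqref{mass} lets us assume that $\hat X/\Xi\to X_\infty$ locally uniformly off $\sA_\infty$. By the choice of $z_*$, $X_\infty\not\equiv0$.

\emph{(b) $\Xi/M\to\infty$.} Then $X_\infty^2=P_\infty/L_\infty$ is rational, with no pole except possibly at $0$. This pole is absent if $p$ is not a wall, and at most simple if $p$ is a wall. When $r/\ell_p\to\infty$, this follows from the weight $\Omega_\Lambda$. When $r/\ell_p$ is bounded, it follows from admissibility, which keeps the roots of $\hat D$ away from $0$. At infinity, the weight gives $X_\infty=O(|\zeta|^{-2/5})$, and $X_\infty=O(|\zeta|^{-9/10})$ for a wall. Hence $X_\infty=0$, a contradiction.

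\emph{(c) $\Xi\asymp M$.} Let $y_\infty=\lim\hat y/\Xi$ and $Y_\infty=y_\infty-X_\infty$. By \eqref{alg2}, $Y_\infty^2$ is a real rational function. As in (b), the weight shows that it has no pole on $\sA_\infty$, except at most a simple one at a wall. By \eqref{rep}, $\Im Y_\infty(x+\ii0)\ge0$ on $\sA_\infty$. By \eqref{twosided}, the real rational function $(Y_\infty/y_\infty)^2$ tends to $1$ at infinity, and $X_\infty/y_\infty$ is a convergent real series in $1/\zeta$. So, in the upper half-plane,
\begin{equation}\label{inf}
X_\infty=O(|\zeta|^{-3/2})\ \text{ if $p$ is an edge},\qquad X_\infty=\frac{\ii a}\zeta+O(|\zeta|^{-2})\ \text{ with }a\in\R\text{ otherwise.}
\end{equation}
We exclude this case in Step 4.

\medskip\noindent\textbf{Step 3: the case $r(z_*)\gtrsim1$.} Let $\Xi=\Lambda N^\delta$. Then $\Xi\lesssim N$, $\fm=o(\Xi)$, and $\cD[\phi_z]=o(N\Xi)$ locally uniformly in $\sU\setminus\sA$. Let $y_\infty,L_\infty$ be the limits of $\ty,L$.

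\emph{(d) $\Xi/N\to0$.} The limit $X_\infty$ of $X/\Xi$ extends holomorphically outside $\sU$. It is $O(z^{-2})$ and has zero periods around the $\sA_h$. By \eqref{DS} and \eqref{Bbound}, $-2L_\infty y_\infty X_\infty=\lim\cB/(N\Xi)$ is holomorphic inside $\sU$. Thus $\sigma X_\infty$ extends meromorphically to $\sU$. Its possible poles off $\cP$ lie in the interior of the limiting region, so they are removable. Those in $\cP$ are removable because $|X_\infty|\lesssim|z-p|^{\delta/2-1}$. Hence $\sigma X_\infty$ is a polynomial of degree less than $g$, and the vanishing of the periods gives $X_\infty=0$. As in (a), \eqref{DS} then gives $X(z_*)=o(\Xi)$, a contradiction.

\emph{(e) $\Xi\asymp N$.} Then $X/N$ tends to the Stieltjes transform $X_\infty\not\equiv0$ of $\lim(\nu/N-\tmu)$. This signed measure has zero mass on each $\sA_h$. With $Y_\infty=y_\infty-X_\infty$, the function $L_\infty Y_\infty^2$ is holomorphic near $\sA$. Since $r_{p,\Lambda}\asymp1$, the weight shows that $Y_\infty^2$ has no pole on $\sA$, except at most simple ones at walls. Again $\Im Y_\infty(x+\ii0)\ge0$.

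\medskip\noindent\textbf{Step 4: a maximum principle excludes (c) and (e).} Let $\fh$ be the imaginary part of a primitive of $X_\infty$ in the upper half-plane. It is harmonic and non-constant. It is continuous up to $\R$, and $\mathcal C^1$ up to $\R$ except at walls. On the domain ($\sA_\infty$ or $\sA$),
$$\partial_{\Re z}\fh=\Im y_\infty-\Im Y_\infty,\qquad \partial_{\Im z}\fh=\Re y_\infty-\Re Y_\infty ,$$
and $\fh$ is locally constant on the rest of $\R$.

In case (e), and in case (c) at an edge, we normalise $\fh$ to vanish at infinity. It then vanishes at both ends of each component of the domain, and it has a positive maximum or a negative minimum. In case (c) at an interior point, $\fh=a\ln|\zeta|+\text{const}+o(1)$ by \eqref{inf}. So in all cases a global maximum or minimum is attained on a compact subset of the interior of the domain.

Let $x_0$ be the rightmost point of maximum, or the leftmost point of minimum. There are points arbitrarily close to $x_0$ where $\partial_{\Re z}\fh<0$. At such points $\Im Y_\infty>\Im y_\infty\ge0$, and since $Y_\infty^2$ is real, $\Re Y_\infty=0$. Therefore $\Re Y_\infty(x_0)=0$.

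Hopf's lemma now gives $\Re y_\infty(x_0)<0$ at a maximum and $\Re y_\infty(x_0)>0$ at a minimum. In case (c) at an interior point this is impossible, because $\Re y_\infty=0$ on $\R$. In the other cases, a maximum must lie to the left of the support of $\Im y_\infty$ in its component. But there $\fh$ is non-increasing and starts from $0$, so the maximum is not positive. Likewise a minimum must lie to the right of the support, where $\fh\ge0$. This is the final contradiction. \qed

\section{Fixed filling fractions: the first two correlators}\label{s:cor}

In this section $\fm\le N^\delta$, and $M_p(e_p)=t$ for all $p$. If $\cP=\emptyset$ we take $t=N$.

\subsection{The inversion operator}

We use the inversion formula of \cite[\S5.2]{BG}. For a function $u$ on $\partial\sT_2$, and $z$ outside $\sT_2$, let
$$
\cT[u](z)=\frac1{\sigma(z)}\Big(\oint_{\partial\sT_2}\frac{\sigma(\zeta)u(\zeta)}{z-\zeta}+P_u(z)\Big),
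$$
where $P_u$ is the polynomial of degree less than $g$ which makes the periods of $\cT[u]$ vanish. If $\sigma u$ is holomorphic in $\sT_2$, then $\cT[u]=0$. By Cauchy's formula,
\begin{equation}\label{inv}
X=\cT[X]+\varpi_{\bm m}+\tfrac12(\cT[f']-f').
\end{equation}
For $z\in\sU\setminus\sT_3$ and $\zeta\in\partial\sT_2$ we have $|z-\zeta|\gtrsim r(z)+r(\zeta)$. Moreover $|\sigma|\asymp r^{1/2}$ near singular edges, and $|\sigma|\asymp1$ at the other such points. Hence $r(z)|\sigma(\zeta)|\lesssim|\sigma(z)||z-\zeta|$, and
\begin{equation}\label{Tbound}
r(z)\,|\cT[u](z)|\lesssim\int_{\partial\sT_2}|u||\dd\zeta| .
\end{equation}
The same holds for the narrow strips. We define
$$
a=\varpi_{\bm m}+\tfrac12(\cT[f']-f')-\tfrac\gamma2\cT[\ty'/\ty],\qquad W_2(z,z')=-\tfrac1\beta\,\cT\big[(\cdot-z')^{-2}\big](z),
\vspace{-1ex}$$
\begin{equation}\label{MQ}
\mathsf M[\varphi]=-\frac\gamma2\oint\varphi\,\cT[y'/y],\qquad \mathsf Q[\varphi]=-\frac1\beta\oint\varphi\,\cT[\varphi'] .
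\end{equation}

Let $\zeta$ run over the zeros and poles off $\sA$ of the factors $H_p(x_p/\eta_p)$ and $1/H_p(x_p/R_p)$, with signed multiplicities $n_\zeta$. Moving the contour to $\partial\sU$ gives
\begin{equation}\label{aform}
a=-\frac\gamma2\,\frac{\ty'}{\ty}+a_{\rm odd},\qquad a_{\rm odd}(z)=\frac1{\sigma(z)}\Big(\frac\gamma2\sum_\zeta\frac{n_\zeta\,\sigma(\zeta)}{z-\zeta}+A_0(z)\Big),
\end{equation}
where $A_0$ is holomorphic and $O(\fm)$ within distance $r_0/2$ of $\sA$. In particular $|a|\lesssim M^\delta/r$ on $\sT_5\setminus\sT_3$, also for the narrow strips.

Taking residues, $-\beta\sigma(z)W_2(z,z')$ equals $\partial_{z'}\frac{\sigma(z)-\sigma(z')}{z-z'}$ plus a polynomial in $z$ which cancels the periods. The coefficients of this polynomial are combinations of the derivatives of $\sigma(z')\oint_{\sA_h}\frac1{\sigma(z)(z-z')}$. Near $\sS$, each of these derivatives is a holomorphic function divided by $\sigma(z')$. Therefore
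\begin{equation}\label{W2}
W_2(z,z)=-\frac{\sigma''(z)}{2\beta\sigma(z)}+\frac{\text{holomorphic}}{\sigma(z)^2}.
\end{equation}
This is meromorphic near $\sS$, with poles at the edges $p$ only, and leading term $\frac1{8\beta(z-p)^2}$.

\subsection{Approximation of the correlators}

Let $F=1$, or $F=X(z')$ with $z'\in\sT_5\setminus\sT_3$. Accordingly, set $\langle F\rangle=1$ or $\langle F\rangle=M(z')^\delta/r(z')$.

\begin{proposition}\label{corr}
We have
\begin{equation}\label{EFX}
\E[FX]=a\,\E F+\mathbf 1_{F\ne1}W_2(\cdot,z')+\cT[u_F]+\sum_{p:\,\eta_p>0}\ \sum_{j=1}^{K_p}c_{p,j}(F)\,\cT\Big[\frac{(\cdot-p)^{-j}}{\sigma}\Big],
\end{equation}
where $|u_F|\lesssim\langle F\rangle M^{2\delta-1}/r$ on $\partial\sT_2$. Moreover $|c_{p,j}(F)|\lesssim\langle F\rangle\ell_p^{j-1/2}$ if $p$ is an edge, and $|c_{p,j}(F)|\lesssim\langle F\rangle\ell_p^{j-1}$ otherwise.
\end{proposition}
\begin{proof}
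By \eqref{IBP} and \eqref{DS}, up to an exponentially small holomorphic term which we absorb in $u_F$,
\begin{equation}\label{DSF}
2N\ty\,\E[FX]=\E[F(X^2+\gamma X')]-\gamma N\ty'\,\E F+L^{-1}\,\E\big[\tfrac2\beta\partial_{\phi_z}F-F\cB\big].
\end{equation}
For $F=X(z')$, the function $\partial_{\phi_z}F=\int\frac{L(x)\dd\nu(x)}{(z-x)(z'-x)^2}$ differs from $L(z)\frac{X(z)-N\ty(z)}{(z-z')^2}$ by a function holomorphic in $z\in\sT_2$. We divide \eqref{DSF} by $2N\ty$ and use \eqref{inv}. In $\sT_2$, $L\ty/\sigma$ vanishes only at the points $p$ with $\eta_p>0$, to order $K_p$. So the holomorphic terms contribute only principal parts at these points. This gives \eqref{EFX} with
$$
u_F=\frac1{2N\ty}\Big(\E[F(X^2+\gamma X')]+\mathbf 1_{F\ne1}\frac{2\,\E X}{\beta(z-z')^2}\Big).
$$
Proposition \ref{local} gives the bound on $u_F$, and it also holds on the narrow contour.

Now move all contours to the narrow one, and evaluate \eqref{EFX} on an arc at distance of order $\ell_p$ from $p$. By Proposition \ref{local}, \eqref{Tbound} and \eqref{aform}, all terms except the last sum are $O(\langle F\rangle/\ell_p)$. Hence so is the last sum. We have $\cT[(\cdot-p)^{-j}/\sigma]=((z-p)^{-j}+P_{p,j})/\sigma$ with fixed polynomials $P_{p,j}$. Let $\hat c$ be the largest of the $|c_{p,j}|$ divided by the announced power of $\ell_p$. Equivalence of norms on polynomials in $\ell_p/(z-p)$ gives $\hat c\lesssim\langle F\rangle+\hat c\max_p\ell_p^{1/2}$. Thus $\hat c\lesssim\langle F\rangle$.
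\end{proof}

By \eqref{growth}, $(\ell_p/e_p)^{1/2}\le t^{-5\delta}$. So the last sum in \eqref{EFX} is small outside $\sT_3$, except for the terms $j=1$ at interior points. Let $\mathfrak a$ be the supremum of $|c_{p,1}(F)|/\langle F\rangle$ over these points and over $F$. It vanishes along (C). On $\sT_5\setminus\sT_3$ we have proved
\begin{equation}\label{moments}
\E X=a+O\Big(\frac{t^{-5\delta}+\mathfrak a}{r}\Big),\qquad \E X^2=a^2+W_2(z,z)+O\Big(\frac{(t^{-5\delta}+\mathfrak a)M^\delta}{r^2}\Big).
\end{equation}
The first estimate also holds on $\partial\sU$.

\section{Fixed filling fractions: the partition function}\label{s:pf}

For a deformation, we define $\Phi$ by \eqref{Phi} with $(\tilde V,\tmu)$ in place of $(V,\mu)$. By \eqref{VU} and an integration by parts,
\begin{equation}\label{dV}
\int\Delta\tilde V\,\dd\nu=2N\,\Sigma(\Delta\tmu,\tmu)+\int f\,\dd\Delta\tmu+\oint X\,\Delta U .
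\end{equation}
We write $\varkappa^\circ=\frac12+\sum_{p\in\mathcal Z}\varkappa_p(\alpha_p^\circ)$. This is the exponent of \cite{BG} for $V^s$.

\subsection{The continuous parts of the path}

\begin{lemma}\label{deriv}
Along (A) and (C), $\dot\Phi=-\frac\beta2I$, where $I=\oint\psi\,\E[X^2+\gamma X']$ up to an exponentially small error. In particular $|I|\lesssim\fK^2t^{2\delta-1}$.
\end{lemma}
\begin{proof}
The logarithmic derivative of the left-hand side of \eqref{Phi} is $-\frac{\beta N}2\E\int\partial_t\tilde V\dd\nu$. The first two terms of \eqref{dV} account for the derivatives of $N^2F^{\{-2\}}$ and of $-\frac{\beta N}2\int f\dd\tmu$. Since $\psi/L$ is holomorphic in $\sT_4$, Equation \eqref{DSF} with $F=1$ gives
$$N\oint\E X\,\dot U=I-\gamma N\oint\psi\ty' .$$
Squeezing the contour onto $\sS$, we find $\oint\psi\ty'=\int\partial_t\tilde\rho\,\ln\tilde\rho=-\partial_t\mathrm{Ent}[\tmu]$. This accounts for the derivative of $NF^{\{-1\}}$. The bound follows from Lemma \ref{psi}, Proposition \ref{local} and \eqref{sizes}.
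\end{proof}

\begin{lemma}\label{anomaly}
Let $\fm\le N^\delta$ and $I_0=\oint\psi\,(a^2+\gamma a'+W_2(z,z))$. Then $I=I_0+O((t^{-5\delta}+\mathfrak a)t^{\delta-1})$. Along (C),
$$\frac\beta2I_0=\frac{\varkappa_\sS-\varkappa^\circ}t+O\Big(\frac\fm t\Big(\frac tN\Big)^{5\delta}\Big).$$
Along (A), for fixed $T_0,T$ and bounded $\fm$, $I_0$ converges uniformly in $t$ as $N\to\infty$. The limit does not depend on $\bm m$ and $f$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{moments}. Put $u=\ty'/\ty$ and
$$
v=\frac{\partial_t\ty}{\ty}=\psi'+\psi u=-\sum_\zeta\frac{n_\zeta\dot\zeta}{z-\zeta}+O(1/N).
$$
By \eqref{aform},
$$a^2+\gamma a'=\gamma^2\big(\tfrac14u^2-\tfrac12u'\big)+a_{\rm odd}^2+\gamma(a_{\rm odd}'-ua_{\rm odd}).$$
The function $\psi a_{\rm odd}^2$ is holomorphic in $\sT_4$. Let $\tilde\alpha_p$ be the exponent of $\ty$ at $p\in\mathcal Z$, so that $\psi'(p)=v(p)/(\tilde\alpha_p+1)$. Using \eqref{W2} and integrating the last term by parts, we get
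\begin{equation}\label{I0}
I_0=\sum_{p\in\mathcal Z}\frac{v(p)}{\tilde\alpha_p+1}\Big(\frac{\gamma^2\tilde\alpha_p(\tilde\alpha_p+2)}4+\frac{\mathbf 1_{p\text{ edge}}}{8\beta}\Big)-\gamma\oint v\,a_{\rm odd} .
\end{equation}
In the last integral, $A_0$ and the term $O(1/N)$ of $v$ contribute $O(\frac\fm t(t/N)^{5\delta})$, because $e_p^{1/2}\le(t/N)^{5\delta}$. We evaluate the rest by the residues outside the contour:
\begin{equation}\label{pairs}
\oint v\,a_{\rm odd}=\frac\gamma2\sum_{\zeta,\zeta'}n_\zeta n_{\zeta'}S(\zeta,\zeta')+O\Big(\frac\fm t\Big(\frac tN\Big)^{5\delta}\Big),\qquad
S(\zeta,\zeta')=\frac{\dot\zeta'}{\sigma(\zeta')}\,\frac{\sigma(\zeta')-\sigma(\zeta)}{\zeta-\zeta'},
\end{equation}
where $S$ is extended to the diagonal by continuity. Pairs attached to different singular points fall into the error term. For pairs attached to the same $p$, we may, with the same error, replace $\sigma$ by its leading behaviour. This is a multiple of $\sqrt{\zeta-p}$ at an edge, and of $\operatorname{sgn}\Im\zeta$ at an interior point. The moving points satisfy $\dot\zeta=(\zeta-p)\dot e_p/e_p$. Up to the error term, \eqref{I0} then depends only on $\eta_p/R_p$, $\dot e_p/e_p$ and $b_p$. This proves the claim for (A).

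Along (C), the multiplicities attached to $p$ add up to $K_p$, and $\dot R/R=1/((\alpha+1)t)$. Thus $v(p)=K\dot R/R$, up to the error term. At an edge, $S(\zeta,\zeta')+S(\zeta',\zeta)=-\dot R/R$. At an interior point, this sum is $-2\dot R/R$ if $\zeta,\zeta'$ lie in opposite half-planes and $0$ otherwise, and each half-plane carries multiplicity $K/2$. In both cases the pairs attached to $p$ contribute $-\frac12K^2\dot R/R$ to the double sum. So the contribution of $p$ to $\frac\beta2tI_0$ is
$$
\frac{K}{(\alpha+1)(\alpha^\circ+1)}\Big(\frac{\fq\,\alpha^\circ(\alpha^\circ+2)}4+\frac{\mathbf 1_{p\text{ edge}}}{16}\Big)+\frac{\fq K^2}{4(\alpha+1)}=\varkappa_p(\alpha)-\varkappa_p(\alpha^\circ),
$$
where we used $\alpha=\alpha^\circ+K$.
\end{proof}

\subsection{The microscopic steps}

Consider a step of (B), and let $\cX^j=\oint X^j\Theta$ for $j=0,1$. Then $\cX^1-\cX^0=2\mathcal E_1$, and \eqref{dV} gives
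\begin{equation}\label{stepB}
\frac{\dd\mathbb P^0}{\dd\mathbb P^1}=\frac{e^{-\frac\beta2\cX^1}}{\E^1e^{-\frac\beta2\cX^1}},\qquad
\Phi^0-\Phi^1=\ln\E^1e^{-\frac\beta2\cX^1}+\tfrac\beta2\mathcal E_1-\big(1-\tfrac\beta2\big)\mathcal E_2 .
\end{equation}
For fixed $T_0$ we have $\eta\lesssim N^{-10\delta}$. Proposition \ref{local} and Lemma \ref{stepBdet} therefore give $\E^j|\cX^1|\lesssim\fK$ for $j=0,1$. By Jensen's inequality, the logarithm in \eqref{stepB} lies between $-\frac\beta2\E^1\cX^1$ and $-\frac\beta2\E^0\cX^1$. Hence
\begin{equation}\label{Bcrude}
|\Phi^0-\Phi^1|\le C(T_0)\,\fK .
\end{equation}

\subsection{Proof of Theorem \ref{fixed}(i)}

Take $T_0=T=1$, and let $\Phi^s$ be the value of $\Phi$ at the end of the path. We claim that
\begin{equation}\label{compare}
|\Phi_N(\bm m,f)-\Phi^s_N(\bm m,f)-(\varkappa_\sS-\varkappa^\circ)\ln N|\le Cs^{2\delta}\fm^2+C_s\fm ,
\end{equation}
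with $C$ independent of $s$. For $\fm\le N^\delta$, this follows from \eqref{Bcrude} and Lemma \ref{anomaly}. For $\fm\ge N^\delta$ we have $\fK\le2\fm N^{-\delta}$ and $\ln N\lesssim\fm$. It then follows from \eqref{Bcrude} and Lemma \ref{deriv}, since $\fK^2\int_1^{sN}t^{2\delta-1}\dd t\lesssim s^{2\delta}\fm^2$.

For the potential $V^s$ we have $\E X=O(\fm)$ on $\partial\sU$, by \eqref{moments} if $\fm\le N^\delta$ and by Proposition \ref{local} otherwise. Interpolating linearly between $0$ and $f$ gives $\Phi_N^s(\bm m,f)-\Phi_N^s(\bm m,0)=O(\|f\|\fm)$.

We now apply \cite[Theorem 1.4]{BG} to $V^s$. For $\bm\epsilon=\bm\epsilon_\star+\bm m/N$ close to $\bm\epsilon_\star$, it states that
\begin{equation}\label{BG}
\Phi^s_N(\bm m,0)=\varkappa^\circ\ln N+N^2\big(F^{\{-2\}}_{\bm\epsilon}-F^{\{-2\}}_{\bm\epsilon_\star}\big)+N\big(F^{\{-1\}}_{\bm\epsilon}-F^{\{-1\}}_{\bm\epsilon_\star}\big)+F^{\{0\}}_{\bm\epsilon}+O(1/N).
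\end{equation}
The coefficients are smooth in $\bm\epsilon$. If $\mu_{\bm\epsilon}$ is the equilibrium measure with filling fractions $\bm\epsilon$, then $-F^{\{-2\}}_{\bm\epsilon}$ is its energy and $F^{\{-1\}}_{\bm\epsilon}=F^{\{-1\}}[\mu_{\bm\epsilon}]$.

The term of order $N^2$ is at least $-C_s|\bm m|^2$. Since the effective potential is nonnegative, this term is at most $\frac\beta2N^2\Sigma(\mu_{\bm\epsilon}-\tmu,\mu_{\bm\epsilon}-\tmu)\le-c_1|\bm m|^2$. Here $c_1$ depends only on $\sA$ and $\beta$, because the logarithmic energy controls the integral of a smooth function equal to $\mathbf 1_{\sA_h}$ on $\sA$. We choose $s$ so that $Cs^{2\delta}\le c_1/10$, and then decrease $\varepsilon$. This proves (i). \qed

\section{Fixed filling fractions: refined results}\label{s:ref}

In this section $\fm$ stays bounded, and all limits are uniform in $\bm m$ and $f$.

\subsection{The non-decaying mode (Proof of Theorem \ref{fixed}(ii))}

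\begin{lemma}\label{neutral}
Fix $T_0$ and $T$. Along (A), $\mathfrak a\le Ct^{-5\delta}+o(1)$ as $N\to\infty$, with $C$ independent of $T_0$ and $T$.
\end{lemma}
\begin{proof}
Let $\chi$ be a real polynomial, and let $\varphi$ be the polynomial part of $\sigma\chi$ at infinity. Set
$$\cX_\chi=\oint\sigma\chi X=\int\varphi\,\dd(\nu-N\tmu)-\tfrac12\oint\sigma\chi f' .$$
We have $\oint\sigma\chi\,\cT[u]=\oint_{\partial\sT_2}\sigma\chi u$, hence $\oint\sigma\chi a=-\frac\gamma2\oint\sigma\chi\,\ty'/\ty$. As the $R_p$ tend to $0$, this converges to $\bar\cX=-\frac\gamma2\oint_{\partial\sU}\sigma\chi\,y'/y$. Indeed $\sum n_\zeta(\sigma\chi)(\zeta)\to0$, because $\sigma$ vanishes at an edge and conjugate points cancel at an interior point.

The function $\sigma\chi-\varphi$ is a Cauchy transform of $\fh=\mathbf 1_\sS\Im(\sigma\chi)(\cdot+\ii0)$. So $\varphi$ is the Hilbert transform of $\fh$ on $\sS$, and
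$$\mathsf q:=-\frac1\beta\oint\sigma\chi\varphi'=\frac1{\pi\beta}\int\fh\,|\partial_x|\fh .$$

We first bound the Laplace transform of $\cX_\chi$. For fixed $\lambda\in\R$, replacing $f$ by $f-\frac{2\lambda}\beta\varphi$ increases $\Phi$ by $\ln\E\exp(\lambda\int\varphi\,\dd(\nu-N\tmu))$. At the point $t=\sqrt N$ of (C), integrating the first estimate of \eqref{moments} in $\lambda$ gives $\ln\E e^{\lambda(\cX_\chi-\bar\cX)}\to\lambda^2\mathsf q/2$.

Between that point and any point of (A), $\Phi$ varies by a quantity independent of $f$, plus an error bounded by a constant $C(T_0,T)$. This follows from Lemma \ref{deriv} on (A), from \eqref{Bcrude} on (B), and from Lemma \ref{anomaly} on (C). The constant is the same for all $\fm\le N^\delta$, so it does not depend on $\lambda$ or $\chi$. Thus, along (A),
$$\limsup_{N\to\infty}\ \ln\E e^{\lambda(\cX_\chi-\bar\cX)}\le2C(T_0,T)+\lambda^2\mathsf q/2 .$$
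Taking $\lambda=\pm\mathsf q^{-1/2}$ gives $\limsup\|\cX_\chi-\bar\cX\|_{L^2}\le C'(T_0,T)\sqrt{\mathsf q}$.

Let $p\in\cP$ be an interior point. We can choose $\chi$ so that $\fh(p)=1$, $\fh$ vanishes at the other singular points, and $\mathsf q$ is arbitrarily small. Indeed, points have zero capacity in $H^{1/2}(\R)$, so there is a smooth function $\fh_0$ supported near $p$ with these properties. We then approximate $\fh_0/\Im\sigma(\cdot+\ii0)$ in $\mathcal C^1(\sS)$ by polynomials with the same values on $\cP$.

Integrate \eqref{EFX} against $\sigma\chi$. We obtain $\E[F(\cX_\chi-\bar\cX)]+o(\langle F\rangle)$ as a sum of three terms.
\begin{itemize}
\item The term $W_2$ gives $O(r(z')^{-1/2})$, which is $o(\langle F\rangle)$ by \eqref{sizes}.
\item Since $|\sigma\chi|\le1+C_\chi r^{1/2}$ on $\partial\sT_2$, the term $u_F$ gives at most $(Ct^{2\delta-1}+o(1))\langle F\rangle$.
\item The principal parts give $c_{p,1}(F)\chi(p)+o(\langle F\rangle)$, with $|\chi(p)|\asymp1$.
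\end{itemize}
By the Cauchy--Schwarz inequality, $|c_{p,1}(F)|/\langle F\rangle\le Ct^{2\delta-1}+C''(T_0,T)\sqrt{\mathsf q}+o(1)$. We let $\mathsf q\to0$.
\end{proof}

At $t=T$ we have $\ty=y$, and $T$ is arbitrary. So \eqref{moments} gives $\E X=a+o(1)$ on $\partial\sU$ for the undeformed model. For the potential $NV+\lambda f$, this reads
$$\E\int f\,\dd(\nu-N\mu)=\int f\dd\omega_{\bm m}+\mathsf M[f]-\tfrac{\beta\lambda}2\mathsf Q[f]+o(1).$$
Multiplying by $-\frac\beta2$ and integrating over $\lambda\in[0,1]$ proves (ii). \qed

\subsection{Convergence of the microscopic steps}

A Nevanlinna function is \emph{particle-generated} if its representing measure is a locally finite sum of unit Dirac masses. We use the following result of Bourgade and Huang.

\begin{theorem}[{\cite[Theorems 1.5 and 1.11]{BH}}]\label{BH}
Let $\beta>0$ be rational. Let $\mathsf s$ be a random particle-generated Nevanlinna function whose values have moments of all orders. Suppose that, for all $n\ge1$ and $w_1,\dots,w_n\in\mathbb C\setminus\R$,
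\begin{equation}\label{BHeq}
\E\Big[(\mathsf s^2-\gamma\mathsf s'-y_\infty^2)(w_1)\prod_{j\ge2}\mathsf s(w_j)\Big]+\frac2\beta\sum_{j\ge2}\E\Big[\partial_{w_j}\frac{\mathsf s(w_1)-\mathsf s(w_j)}{w_1-w_j}\prod_{l\ne1,j}\mathsf s(w_l)\Big]=0,
\end{equation}
with $y_\infty^2(w)=-1$, respectively $y_\infty^2(w)=w$. Then the poles of $\mathsf s$ form the $\mathrm{Sine}_\beta$ process, respectively the $\mathrm{Airy}_\beta$ process.
\end{theorem}

\begin{lemma}\label{Blimit}
Assume Hypothesis \ref{rat} and fix $T_0$. For each step of (B), $\Phi^0-\Phi^1$ converges as $T\to\infty$ and $T/N\to0$. The limit does not depend on $\bm m$ and $f$.
\end{lemma}
\begin{proof}
We work under $\mathbb P^1$ at the scale $r=\eta$, with the notation of \S\ref{s:scale}. The roots of $\hat L$ go to infinity, so $\hat D\to1$ and $\hat L\to\pm1$. By Lemma \ref{stepBdet}, after a fixed dilation and possibly a reflection, $\hat y$ tends to one of the two functions $y_\infty$ of Theorem \ref{BH}.

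By \eqref{mass} and Proposition \ref{local}, $\hat Y$ is tight and has bounded moments on compact subsets of $\mathbb C\setminus\R$. Let $\mathsf s$ be a limit in law. The same two estimates, applied at the scales $u\eta$ with $u\ge1$, show that $\mathsf s(\ii u)-y_\infty(\ii u)=O(u^{-9/10})$ and that $\mathsf s$ has $O(u^{3/2})$ poles in $[-u,u]$. The implied random constants have moments of all orders. By \eqref{rep}, $\mathsf s$ differs from $\sum_\xi(\frac1{\xi-w}-\frac\xi{1+\xi^2})$ by a real polynomial, where $\xi$ runs over its poles. The behaviour on $\ii\R$ forces this polynomial to be a constant, and determines the constant. So $\mathsf s$ is a particle-generated Nevanlinna function, and it is a function of its poles.

Apply \eqref{IBP} to $F=\prod_{j\ge2}\hat Y(w_j)$ and to the vector field in the proof of Lemma \ref{noise}. By \eqref{Bbound}, $\cI_{2J}\hat\cB\to0$ in every $L^q$. In the limit, $\cI_{2J}$ annihilates the left-hand side of \eqref{BHeq}, which is therefore a polynomial in $w_1$. This polynomial tends to $0$ as $w_1=\ii u\to\infty$, because $\mathsf s^2-\gamma\mathsf s'-y_\infty^2=O(u^{-2/5})$. Hence \eqref{BHeq} holds, and Theorem \ref{BH} determines the law of $\mathsf s$. So $\hat X$ converges in law.

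By Lemma \ref{stepBdet} and Proposition \ref{local}, the part of $\cX^1$ coming from $|z-p|\ge u\eta$ is $O(u^{-9/10})+o(1)$ in $L^1$. Thus $\cX^1$ converges in law under $\mathbb P^1$. Finally, \eqref{stepB} and the bounds following it give
$$\E^1\big[e^{-\frac\beta2\cX^1}\mathbf 1_{|\cX^1|>u}\big]\lesssim\mathbb P^0(|\cX^1|>u)\lesssim1/u .$$
So $\E^1e^{-\frac\beta2\cX^1}$ converges to a positive limit. We conclude by \eqref{stepB} and Lemma \ref{stepBdet}.
\end{proof}

\subsection{Proof of Theorem \ref{fixed}(iii)}

We add up the three parts of the path, using Lemmas \ref{anomaly}, \ref{neutral} and \ref{Blimit}. There are constants $c(T_0,T,s)$ such that, uniformly for bounded $\bm m$,
$$
\limsup_{N\to\infty}\big|\Phi_N(\bm m,0)-\Phi_N^s(\bm m,0)-(\varkappa_\sS-\varkappa^\circ)\ln N-c(T_0,T,s)\big|\lesssim T_0^{-4\delta}+s^{5\delta}+\epsilon(T_0,T),
$$
where $\epsilon(T_0,T)\to0$ as $T\to\infty$ for fixed $T_0$.

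The derivative of $\mu_{\bm\epsilon}$ at $\bm\epsilon_\star$ in the direction $\bm m$ is $\omega_{\bm m}$ \cite[Appendix A.2]{BG}. So \eqref{BG} gives
$$\Phi_N^s(\bm m,0)=\varkappa^\circ\ln N+F^{\{0\}}_{\bm\epsilon_\star}+\ii\pi\bm m\cdot\bm\tau\cdot\bm m+2\ii\pi\bm v^s\cdot\bm m+o(1),$$
where $\bm v^s$ is defined like $\bm v$, with the density associated to $V^s$. By dominated convergence, $\bm v^s\to\bm v$ as $s\to0$, uniformly in the $b_p$.

Choose $T_0$ large, then $T$ large, then $s$ small. We find that $\Phi_N(\bm m,0)-\varkappa_\sS\ln N-\ii\pi\bm m\cdot\bm\tau\cdot\bm m-2\ii\pi\bm v\cdot\bm m$ eventually stays in an arbitrarily short interval. So it converges to a constant $F^{\{0\}}$. \qed

\section{Asymptotics in the initial model}\label{s:sum}

\subsection{Decomposition of the partition function}

Let $\sA_w$ be a small neighbourhood in $\sB$ of the well $w$. Outside $\sA\cup\bigcup_w\sA_w$, $U$ is bounded below by a positive constant. By \cite[Lemma 3.1]{BG}, restricting the particles to this union multiplies $Z_N$ by $1+O(e^{-cN})$.

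Let $n_w$ be the number of particles in $\sA_w$. Put $n=\sum_wn_w$ and $N'=N-n$, and denote these particles by $x_1,\dots,x_n$. The other $N'$ particles form the model \eqref{Phi} with $N'$ in place of $N$ and
$$f=f_x=nV-2\sum_j\ln|x_j-\cdot|,\qquad \|f_x\|\lesssim n .$$
By the large deviation principle \cite[Theorem 1.1]{BG}, we may assume $n+|\bm m|\le\varepsilon'N$ for any fixed $\varepsilon'>0$. Since $\int V\dd\mu=2\Sigma(\mu,\mu)$, we have
$$
N'^2F^{\{-2\}}-\frac{\beta N'}2\int f_x\dd\mu-\frac{\beta N}2\sum_jV(x_j)=(N^2-n^2)F^{\{-2\}}-\frac\beta2\sum_j(N'U+nV)(x_j).
$$
Consequently $Z_N=(1+o(1))\,N^{\frac\beta2N+\varkappa_\sS}e^{N^2F^{\{-2\}}+NF^{\{-1\}}}\sum_{\bm n}z_{\bm n}$, where
\begin{equation}\label{zn}
z_{\bm n}=\frac{c_{n,N}\,N^{(1-\frac\beta2)n}}{\prod_wn_w!}\int_{\prod_w\sA_w^{n_w}}\ \sum_{\bm m}\frac{e^{\Phi_{N'}(\bm m,f_x)}}{N'^{\,\varkappa_\sS}}\ \prod_{i<j}|x_i-x_j|^\beta\prod_je^{-\frac\beta2(N'U+nV)(x_j)}\dd x_j .
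\end{equation}
Here $\bm m\in\mathbb Z^g-N'\bm\epsilon_\star$ is restricted as above. The factor $c_{n,N}$ is $e^{O(n^2)}$, has a positive limit for fixed $n$, and equals $1$ for $n=0$.

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

By Theorem \ref{fixed}(i), the sum over $\bm m$ in \eqref{zn} is at most $Ce^{Cn^2}$. For fixed $n$ it is also bounded below. For fixed $\bm n$, we rescale $x_j-w$ by $N^{-1/d_w}$ and obtain
\begin{equation}\label{wells}
z_{\bm n}\asymp\prod_wN^{(1-\frac\beta2)n_w-\frac1{d_w}\left(n_w+\frac\beta2n_w(n_w-1)\right)} .
\end{equation}
The exponent is the expression maximised in \eqref{kappa}.

For large $n$, we rescale instead by $(n_w/N)^{1/d_w}$, and we use $|u-u'|\le(1+|u|)(1+|u'|)$. The most populated well gives
$$z_{\bm n}\le\exp\big(-cn^2\ln(N/n)+Cn^2+Cn\ln N\big).$$
If $\varepsilon'$ is small, the term $Cn^2$ is absorbed by the first one. Since $n\ln(N/n)$ increases for $n\le N/e$, there is $n_0$ such that $z_{\bm n}\le N^{-n}$ for $n_0\le n\le\varepsilon'N$. These terms are negligible, because $z_{\bm 0}\asymp1$. With \eqref{wells}, this proves Theorem \ref{main1}.

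Now assume Hypothesis \ref{rat} and fix $\bm n$. After rescaling, $f_x$ tends to $f_{\bm n}=nV-2\sum_wn_w\ln|w-\cdot|$. Theorem \ref{fixed}(i) provides domination, and parts (ii) and (iii) give the asymptotics of each term. Hence $z_{\bm n}$ is equivalent to the right-hand side of \eqref{wells} multiplied by
$$
C_{\bm n}\,\vartheta\big[\begin{smallmatrix}-N'\bm\epsilon_\star\\ \bm 0\end{smallmatrix}\big](\bm v_{\bm n}|\bm\tau),\qquad\text{where}\quad
2\ii\pi\,\bm v_{\bm n}\cdot\bm m=2\ii\pi\,\bm v\cdot\bm m-\frac\beta2\int f_{\bm n}\,\dd\omega_{\bm m}
$$
and $C_{\bm n}>0$. Keeping the maximising $\bm n$ proves Theorem \ref{main2}. \qed

\end{document}
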